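\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Obb}{\mathbb{O}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\m}{^{-1}}
\newcommand{\newword}[1]{\textsl{#1}}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\smat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\PP}{P}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
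\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[Failure of Lagrange's theorem]{Lagrange's theorem fails\\
for the continued fractions of Rosen and Brun}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Lagrange's theorem, the continued fraction of a quadratic irrational is eventually periodic. We prove that this property is lost in both classical generalizations of continued fractions, to number fields and to higher dimension. For every nonarithmetic Hecke group, infinitely many quadratic extensions of the invariant trace field contain points whose Rosen continued fraction is not eventually periodic; for the golden group, the roots of $x^2-(\sqrt5-1)x-1$ are such points. For every $n\ge9$ there are number fields of degree $n$, among them all totally real fields when $n$ is odd, which have a basis whose Brun continued fraction is not eventually periodic. The Weil height tends to infinity along all these orbits.

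Both proofs rest on time reversal. A periodic orbit that has one center of symmetry must have a second one, and we construct points for which the second center cannot exist. The obstruction is a congruence modulo $4$ in the first case, and the lattice $E_8$ in the second.
\end{abstract}

\thanks{\emph{2020 Math.~Subj.~Class.}: 11J70; 11F06; 11H55; 37P30.}

\maketitle

\section{Introduction}\label{intro}

Ordinary continued fractions terminate on rational numbers, and are eventually periodic on quadratic irrationals. The algorithm can be generalized by taking its matrices over the integers of a totally real field $K$, or by taking them of size $n>2$. Either way, the basic problem is to find out whether these two theorems survive.

Panti~\cite{panti} deals with the first one. For each commensurability class of noncocompact triangle groups with quadratic invariant trace field $K$, he builds a Gauss map that drives down the Weil height of the points of $K$ until a cusp is reached. This reproves termination results of Leutbecher~\cite{leutbecher} and McMullen~\cite{mcmullen}. We are concerned here with the second theorem, that is, with the following property of a c.f.~algorithm.
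\begin{itemize}
\item[(L)] For an algorithm over $K$: every real point which is quadratic over $K$ has an eventually periodic orbit. For an algorithm acting on vectors with $n$ coordinates: every vector whose coordinates are a $\Qbb$-basis of a real number field of degree $n$ has an eventually periodic orbit.
\end{itemize}
Periodicity, when it occurs, is detected by a finite computation. No such computation can establish aperiodicity, because a height that has been rising for a million steps might still come down. This is what makes (L) hard to disprove.

The oldest algorithms of the first kind are those of Rosen~\cite{rosen}. They are attached to the Hecke groups $G_q=\Delta(2,q,\infty)$, and their eventually periodic points are hyperbolic fixed points of $G_q$. Describing these points is a long-standing problem; see~\cite{schmidtsheingorn}, \cite{rosentowse}, \cite{hmty}, and the recent account in~\cite{winsor}. We prove in Theorem~\ref{thmA} that
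\begin{itemize}
\item[(A)] the Rosen algorithm satisfies (L) only for the arithmetic groups, $q=3,4,6$.
\end{itemize}
In particular, (L) fails for $q=5,8,10,12$, where the termination theorem holds. For the corresponding maps in~\cite{panti} the height of the points of $K$ always comes down, while that of suitable quadratic points tends to infinity.

For algorithms of the second kind, (L) is the periodicity problem that goes back to Hermite and Jacobi; see~\cite{schweiger}, \cite{karpenkov}. Numerical evidence against it has been available for a long time, both for the Jacobi--Perron algorithm~\cite{elsnerhasse} and for Brun's algorithm~\cite{brun} in the form given to it by Podsypanin~\cite{podsypanin}, also known as the modified Jacobi--Perron algorithm~\cite{tamurayasutomi}. To the best of our knowledge, no basis of any number field had been proved to be aperiodic for either algorithm. We prove in Theorem~\ref{thmB} that
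\begin{itemize}
\item[(B)] the Brun algorithm fails (L) for every $n\ge9$. If $n$ is odd, it fails in every totally real field of degree $n$.
\end{itemize}

Neither proof follows an orbit. Both algorithms are reversible, and we start from a point at which the past mirrors the future. If the orbit were periodic, the same would happen again after half a period. Such centers of symmetry solve a positive definite quadratic problem, so there are few of them, and it remains to rule them out. Playing the two centers of a palindromic period against each other is an old idea. It underlies Legendre's construction of two-square representations from the period of $\sqrt p$, and the theory of reciprocal geodesics~\cite{sarnak}. There periodicity is known and the second center is deduced; we argue in the opposite direction.

In~\S\ref{hecke} we state (A) precisely and reduce it to a question about binary quadratic forms. We answer that question in~\S\ref{modtwo} by reducing $G_q$ modulo $2$, a device used in~\cite{borhorosenberger} and~\cite{wolfart} to produce points that are not cusps. In~\S\ref{brun} we reduce (B) to the construction of a unimodular lattice, and in~\S\ref{lattices} we construct it. The tool is the $p$-adic Ratner theorem, applied in the way introduced by Vatsal~\cite{vatsal} for Heegner points.

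Several neighboring questions remain open. Our method says nothing about the points of $K$ itself when $K$ has degree at least $3$; see~\cite{arnouxschmidt} and the questions in~\cite[\S1]{winsor}. It does not apply to the Jacobi--Perron algorithm, which lacks the required symmetry, nor to the Brun algorithm for $3\le n\le8$. Finally, the points in (A) are explicit, while for those in (B) we only prove existence.

\section{Hecke groups and reversed geodesics}\label{hecke}

\begin{notation}
We fix $q\ge3$ and let $\lambda=2\cos(\pi/q)$, $\mu=\lambda^2$, $K=\Qbb(\mu)$. The field $K$ is totally real of degree $d=\varphi(q)/2$, and its ring of integers is $\Obb=\Zbb[\mu]$. If $q$ is odd, then $\lambda$ is a unit of $\Obb$. We denote by $\Gamma^\pm$ the group generated, modulo $\pm1$, by
\[
J=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\qquad
F=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
P=\begin{pmatrix}1&-\lambda\\0&-1\end{pmatrix}.
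\]
These matrices act on the hyperbolic plane as the reflections in the sides of the triangle with vertices $i$, $\exp(i\pi/q)$, $\infty$. The orientation-preserving subgroup of $\Gamma^\pm$ is the \newword{Hecke group} $G_q$. It contains the rotations
\[
S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
R=\begin{pmatrix}\lambda&-1\\1&0\end{pmatrix}
\]
around $i$ and $\exp(i\pi/q)$, of order $2$ and $q$.
\end{notation}

The cusps of $G_q$ lie in $\lambda K\cup\set\infty$. Accordingly, we call a real number $x$ a \newword{quadratic point} if $x/\lambda$ has degree $2$ over $K$. For $q=3,4,6$ the substitution $x\mapsto x/\lambda$ conjugates $G_q$ to a group sharing a finite-index subgroup with $\PSL_2\Zbb$, and every quadratic point is a hyperbolic fixed point by Lagrange's theorem.

\begin{theorem}\label{thmA}
Let $q\ne3,4,6$. Then there are quadratic points $x$ whose stabilizer in $G_q$ is trivial. They can be chosen so that $K(x/\lambda)$ runs through infinitely many totally real quadratic extensions of $K$.
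\end{theorem}

The Rosen algorithm subtracts from $x$ the nearest multiple of $\lambda$, replaces the remainder by the inverse of its absolute value, and repeats. Each step is an expanding element of $\Gamma^\pm$, so a point with an eventually periodic orbit is fixed by an element of $G_q$ of infinite order. The same holds for a Gauss map in the sense of~\cite[\S2]{panti} whose group shares a finite-index subgroup with $G_q$. Indeed, a nonempty product of its defining matrices maps $[0,\infty]$ to a proper subinterval, and thus has infinite order.

\begin{corollary}\label{corA}
Let $x$ be as in Theorem~\ref{thmA}. Then the orbit of $x$ under any of the above algorithms is infinite and not eventually periodic, and the Weil height tends to infinity along it.
\end{corollary}
\begin{proof}
The point $x$ is not a cusp, so the algorithm does not stop. The points of the orbit are pairwise distinct and lie in a fixed number field. By Northcott's theorem~\cite[Theorem~1.6.8]{bombierigubler}, only finitely many of them have height below any given bound.
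\end{proof}

This applies, after conjugation, to the maps constructed in~\cite[\S3]{panti} for the classes of $\Delta(2,q,\infty)$, with $q=5,8,10,12$.

We represent quadratic points by traceless matrices
\[
w=(a,b,c)=\begin{pmatrix}a&\lambda b\\\lambda c&-a\end{pmatrix},\qquad a,b,c\in\Obb.
\]
The \newword{discriminant} of $w$ is $D=a^2+\mu bc$. The group $\Gamma^\pm$ acts on these matrices by $g\cdot w=gwg\m$, preserving $D$. Explicitly,
\begin{equation}\label{action}
\begin{gathered}
J\cdot w=(a,-b,-c),\qquad F\cdot w=(-a,c,b),\\
P\cdot w=(a-\mu c,\;\mu c-2a-b,\;-c).
\end{gathered}
\end{equation}
Assume that $D$ is positive and not a square in $K$. Then $w$ fixes the two quadratic points $x=(a\pm\sqrt D)/(\lambda c)$, and we call the geodesic joining them the \newword{axis} of~$w$. An involution $\iota$ of $\Gamma^\pm$ \newword{reverses} $w$ if it exchanges the endpoints of the axis. This amounts to $\iota\cdot w=-w$, and also to $\tr(\iota w)=0$.

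Every involution of $\Gamma^\pm$ is conjugate to one that fixes a side or a vertex of the triangle. Moreover, $P$ is conjugate to $F$ when $q$ is odd. Hence every involution is conjugate to an element of
\[
\Ical=\begin{cases}\set{J,F,S},&\text{if $q$ is odd};\\
\set{J,F,P,S,R^{q/2}},&\text{if $q$ is even}.\end{cases}
\]
Since $R^{q/2}$ is proportional to $2R-\lambda$, the conditions for reversing $w$ are the following:
\begin{equation}\label{table}
\begin{array}{c|c|c|c|c}
J&F&P&S&R^{q/2}\\\hline
a=0&c=-b&\mu c=2a&c=b&c=a+b
\end{array}
\end{equation}

\begin{lemma}\label{second}
Let $\iota\in\Ical$ be a half-turn, let $o$ be its center, and let $\Gamma^\pm_o$ be the stabilizer of $o$. Let $w$ have positive nonsquare discriminant and be reversed by $\iota$. Assume that, for every $w'\in\Gamma^\pm\cdot w$:
\begin{itemize}
\item[(i)] no element of $\Ical\setminus\set\iota$ reverses $w'$;
\item[(ii)] if $\iota$ reverses $w'$, then $w'\in\Gamma^\pm_o\cdot w$.
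\end{itemize}
Then the endpoints of the axis of $w$ have trivial stabilizer in $G_q$.
\end{lemma}
\begin{proof}
Suppose that $1\ne g\in G_q$ fixes an endpoint $x$; then $g$ has infinite order. The square of any element of $G_q$ has diagonal entries in $\Obb$ and off-diagonal entries in $\lambda\Obb$. So the fixed point equation of $g^2$, written in the variable $x/\lambda$, has coefficients in $K$. Therefore $g^2$ fixes the other endpoint as well, and is a translation along the axis.

The stabilizer of the axis in $\Gamma^\pm$ acts on it discretely, and contains both this translation and $\iota$. It thus acts as an infinite dihedral group, with $o$ among the centers of reflection. Let $o'$ be the next center. In an infinite dihedral group adjacent centers lie in different orbits, so no element of $\Gamma^\pm$ preserves the axis and maps $o'$ to $o$.

The reflection of the axis at $o'$ is induced by an involution $\iota'\in\Gamma^\pm$, which is either the half-turn around $o'$ or the reflection in the perpendicular geodesic. Choose $h\in\Gamma^\pm$ with $h\iota'h\m\in\Ical$. This involution reverses $h\cdot w$. By~(i) it equals $\iota$, so $h$ maps $o'$ to $o$. By~(ii) we have $sh\cdot w=w$ for some $s\in\Gamma^\pm_o$. Then $sh$ preserves the axis and maps $o'$ to $o$, a contradiction.
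\end{proof}

On the matrices reversed by a half-turn, the discriminant is the norm form of a totally imaginary quadratic extension $K'$ of $K$. To verify~(ii) we will use two standard facts about such a field.
\begin{itemize}
\item[(P1)] If $z,z'$ generate the same ideal and $z\bar z=z'\bar z'$, then $z'/z$ is a root of unity, by Kronecker's theorem. In particular, if $z$ is a prime element, then the integers of $K'$ of relative norm $z\bar z$ are the products of $z$ or $\bar z$ by roots of unity.
\item[(P2)] Every invertible residue class modulo $4$ contains generators $z$ of infinitely many unramified prime ideals of degree one. This is Dirichlet's theorem for ray classes. For such a $z$, the totally positive number $D=z\bar z$ generates a prime ideal of $K$, and is therefore not a square.
\end{itemize}

\section{Reduction modulo $2$}\label{modtwo}

In this section we prove Theorem~\ref{thmA} by exhibiting matrices $w$ that satisfy the hypotheses of Lemma~\ref{second}. In each case $D$ is totally positive and has valuation $1$ at a prime that can be chosen in infinitely many ways; this gives the infinitely many fields $K(\sqrt D)$. Note that $d\ge2$ throughout.

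The basic observation is that $J\equiv1\pmod2$. Hence, modulo $2$, the group $\Gamma^\pm$ acts through the finite dihedral group generated by $F$ and $P$.

\subsection{Case $q$ odd}\label{odd}
We take $\iota=S$ and $o=i$, so that $\Gamma^\pm_o=\set{1,J,F,S}$. The matrices reversed by $S$ are
\[
w=\begin{pmatrix}a&\beta\\\beta&-a\end{pmatrix},\qquad a,\beta\in\Obb.
\]
We identify $w$ with the element $z=a+i\beta$ of $\Obb[i]$, which is the ring of integers of $K'=K(i)$ because $K$ has odd discriminant. Then $D=z\bar z$, and $\Gamma^\pm_o\cdot w$ corresponds to $\set{\pm z,\pm\bar z}$. The only roots of unity in $K'$ are $\pm1,\pm i$, since $s^2+t^2=1$ in $\Obb$ forces $s\in\set{0,\pm1}$.

The image of $\Gamma^\pm$ in $\GL_2(\Obb/2)$ is dihedral, of order twice a divisor of $q$. Let $\Sigma$ be the conjugacy class of $S$ in it. This class has at most $q$ elements and contains $P$, and $S$ is its only element that commutes with $S$. Each element of $\Sigma$ has trace zero, hence two equal diagonal entries, and this \newword{diagonal value} is unchanged under conjugation by $S$. There are thus at most $(q+1)/2$ diagonal values, and one of them, that of $P$, equals $1$.

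A residue field of $\Obb$ above $2$ has $2^f$ elements, where $q$ divides $2^f\pm1$. So $\Obb/2$ has at least $q-2$ units, and $q-2>(q-1)/2$. We can therefore choose $a_0\in\Obb/2$ such that $a_0+1$ is a unit and $a_0$ is not a diagonal value. Then $a_0+i$ is invertible modulo $2$, and we choose a prime element $z\equiv a_0+i\pmod2$ as in~(P2).

Let $w'=\smat{a'}{\beta'}{\gamma'}{-a'}$ be in $\Gamma^\pm\cdot w$. As $w\equiv a_0+S\pmod 2$, we have $w'\equiv a_0+S'$ for some $S'\in\Sigma$. By the choice of $a_0$ we get $a'\ne0$, so $J$ does not reverse $w'$.

Suppose that $F$ or $S$ reverses $w'$, that is, $\gamma'=\mp\beta'$. Then $S'$ has equal off-diagonal entries, hence commutes with $S$ and equals it. Thus
\[
a'\equiv a,\qquad\beta'\equiv\beta\equiv1\pmod2.
\]
If $\gamma'=-\beta'$, then $D=a'^2-\beta'^2\equiv a^2-1\pmod4$, whereas $D=a^2+\beta^2\equiv a^2+1$. This proves~(i). If $\gamma'=\beta'$, then $z'=a'+i\beta'$ has norm $z\bar z$, and by~(P1) it is one of $\pm z,\pm\bar z,\pm iz,\pm i\bar z$. The last four are congruent to $1+ia_0$ modulo $2$, while $z'\equiv a_0+i$ and $a_0\ne1$. This proves~(ii).

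\begin{example}\label{golden}
Let $q=5$, so that $\lambda$ is the golden ratio and $\Obb/2$ is the field with four elements. The elements of $\Sigma$ are
\[
\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\\lambda&1\end{pmatrix},\quad
\begin{pmatrix}\lambda&1\\\lambda&\lambda\end{pmatrix},\quad
\begin{pmatrix}\lambda&\lambda\\1&\lambda\end{pmatrix},
\]
so $a_0=\lambda+1$. The number $z=(\lambda-1)+i$ is a prime element, because $z\bar z=3-\lambda$ has norm $5$. Therefore the root
\[
x=\frac{\sqrt5-1+\sqrt{10-2\sqrt5}}2=1.7936\cdots
\]
of $x^2-(\sqrt5-1)x-1$ has an aperiodic Rosen expansion. The Galois conjugate polynomial is $x^2+2\lambda x-1$. Its positive root satisfies $x=1/(2\lambda+x)$, and has period one.
\end{example}

\subsection{Preliminaries for even $q$}\label{even}
For the rest of the section $q$ is even, $\iota=R^{q/2}$, and $o=\exp(i\pi/q)$. Thus $\Gamma^\pm_o$ is the group generated by $F$ and $P$, or equivalently by $F$ and $R$. Let $\zeta=\exp(2\pi i/q)$ and $K'=\Qbb(\zeta)$. The number $1+\zeta$ has trace and norm both equal to $\mu$, and $\Zbb[\zeta]=\Obb\oplus\Obb(1+\zeta)$. We identify the matrix $w=(a,b,a+b)$ with
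\[
z=a+b(1+\zeta).
\]
Then $D=z\bar z$, and~\eqref{action} shows that $R$ acts by $z\mapsto\zeta z$ and $F$ by $z\mapsto\zeta\bar z$. All roots of unity of $K'$ are powers of $\zeta$. Hence, by~(P1), \emph{condition~\textup{(ii)} holds whenever $z$ is a prime element}.

Let $w'=(a',b',c')\in\Gamma^\pm\cdot w$, and set $z'=a'+b'(1+\zeta)$. Since $\Gamma^\pm$ acts modulo $2$ through $\Gamma^\pm_o$, we have
\begin{equation}\label{orbit}
c'\equiv a'+b',\qquad z'\equiv\zeta^kz\ \text{ or }\ z'\equiv\zeta^k\bar z\pmod2,
\end{equation}
for some $k$. By~\eqref{table}, condition~(i) can fail in three ways.
\begin{itemize}
\item[(a)] $J$ reverses $w'$. Then $a'=0$, and $\mu$ divides $D$.
\item[(b)] $F$ or $S$ reverses $w'$. Then $a'\equiv0\pmod2$ and $D\equiv\pm\mu b'^2\pmod4$.
\item[(c)] $P$ reverses $w'$. Then $\mu c'\equiv0\pmod2$ and $D=a'^2+2a'b'$.
\end{itemize}
In~(b) the class of $z'$ modulo $2$ determines $D$ modulo $4$ up to sign, and in~(c) it determines it exactly.

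In~(a) and~(b) we have $z'\equiv b'(1+\zeta)$ modulo $2$. In~(c) we have $z'\equiv c'+b'\zeta$, so that $\zeta\m z'-\zeta\bar z'\equiv c'(\zeta\m-\zeta)$. The last expression vanishes modulo $2$. Indeed, if $q/2$ is odd then $\mu$ is prime to $2$; if $q/2$ is even then $1+\zeta$ and $1-\zeta$ are associates, and hence so are $\mu$ and $\zeta\m-\zeta$. Summing up,
\begin{equation}\label{kinds}
\begin{aligned}
z'&\equiv\zeta\bar z'\pmod2&&\text{in (a) and (b)},\\
z'&\equiv\zeta^2\bar z'\pmod2&&\text{in (c)}.
\end{aligned}
\end{equation}
We will also use the fact that the only roots of unity congruent to $1$ modulo $2$ are $\pm1$.

\subsection{Case $q\equiv0\pmod4$}\label{four}
We choose a prime element $z\equiv1+2t(1+\zeta)\pmod4$ as in~(P2), with $t\in\Obb$ to be determined. Then $D\equiv1+2\mu t\pmod4$ and $z'\equiv\zeta^k\pmod2$. By~\eqref{kinds}, (a) and~(b) require $\zeta^{2k-1}=\pm1$, which is impossible because $q/2$ is even. Similarly, (c) requires $\zeta^{2k-2}=\pm1$, so that $z'\equiv\zeta$ or $z'\equiv i\zeta$. In the first case $a'\equiv b'\equiv1\pmod2$ and $D\equiv3\pmod4$. The second case gives one more residue of $D$ modulo $4$.

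It is enough to show that $1+2\mu t$ takes at least two values other than $3$ modulo~$4$. If $q$ is not a power of $2$, then $\mu$ is a unit and there are $2^d-1\ge3$ such values. If $q$ is a power of $2$, then $\mu$ generates the totally ramified prime above $2$. There are then $2^{d-1}\ge2$ values, none of which is $3$. So~(i) holds for a suitable $t$.

\subsection{Case $q=2m$, with $m\ge5$ an odd prime power}
We choose $z$ as in~\S\ref{four}. Now $\mu$ generates a prime ideal of odd norm, and we take $D$ prime to it; this excludes~(a). The order of $\zeta$ modulo $2$ is the odd number $m$. Thus each of the two congruences in~\eqref{kinds} is satisfied by exactly one class $z'\equiv\zeta^k$, and (b) and~(c) together account for at most three residues of $D$ modulo $4$. Since $1+2\mu t$ takes $2^d\ge4$ values, (i) holds for a suitable $t$.

\subsection{Case $q=2m$, with $m\ne15$ odd and not a prime power}
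The prime $2$ is unramified in $K'$. Let $f$ be its residue degree in $K$. The image of the endomorphism $z\mapsto z/\bar z$ of $(\Zbb[\zeta]/2)^*$ has order $(2^f\mp1)^{d/f}$, according as the primes above $2$ split or remain inert in $K'$. In either case $m$ divides $2^f\mp1$. So this image is larger than the group generated by $\zeta$, which has order $m$, unless $m=2^d\mp1$.

The latter equality and the bound $2d=\varphi(m)\ge\sqrt m$ give $d\le8$, and inspection leaves only $m=3,5,7,9,15$, all of which are excluded here. We can therefore choose a prime element $z$ as in~(P2) such that $z/\bar z$ is not congruent to a power of $\zeta$ modulo $2$. By~\eqref{orbit} the same is true of $z'/\bar z'$, and (i) follows from~\eqref{kinds}.

\subsection{Case $q=30$}
The ring $\Zbb[\zeta]$ is a principal ideal domain, and $(2)=(\varpi)(\bar\varpi)$ for two distinct prime ideals. We take $z=\varpi z_0$, where $z_0$ generates an odd unramified prime of degree one modulo which $-1$ is a square and $\varpi\bar\varpi$ is not. Since $\varpi\bar\varpi$ has odd valuation at $\varpi$, it is not a square in $K'(i)$, and Chebotarev's theorem provides infinitely many such primes.

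By~\eqref{orbit}, $z'$ is divisible by exactly one of $\varpi,\bar\varpi$, and $\bar z'$ is divisible exactly by the other. So neither congruence in~\eqref{kinds} can hold, which proves~(i).

By~(P1), the elements of norm $z\bar z$ form two $\Gamma^\pm_o$-orbits, represented by $z$ and by $z^*=\bar\varpi z_0$. To prove~(ii) we must show that $z^*$ is not in the $\Gamma^\pm$-orbit of $z$. We use a genus character. As $-\zeta$ has odd order, $\mu=(1+\zeta)^2/\zeta$ is a nonzero square modulo $z_0$. Let $(a,b,c)$ be any matrix of discriminant $D$. Modulo $z_0$ we have $a^2+\mu bc\equiv0$, so $bc$ is a square; moreover $b,c$ do not both vanish, because $z_0^2$ does not divide $D$. Let $\chi(a,b,c)$ be the Legendre symbol modulo $z_0$ of whichever of $b,c$ is nonzero.

By~\eqref{action}, $\chi$ is invariant under $J$, $F$, and $P$; for $P$, note that $c\equiv0$ implies $a\equiv0$. On the other hand $b=(z-\bar z)/(\zeta-\zeta\m)$, so the entries $b$ of $z^*$ and of $z$ have ratio $\varpi/\bar\varpi$ modulo $z_0$. This ratio is not a square, and $\chi$ separates $z$ from $z^*$. The proof of Theorem~\ref{thmA} is complete. \qed

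\section{The Brun algorithm}\label{brun}

Brun's algorithm acts on $n$ positive numbers by subtracting the second largest from the largest. We only consider numbers that are linearly independent over $\Qbb$, so ties and zeros never occur. An orbit is \newword{eventually periodic} if two of its vectors are proportional up to a permutation of the coordinates. This is the weakest of the usual definitions, and it does not depend on whether the coordinates are sorted after each step.

\begin{definition}
A real number field of degree $n$ is \newword{symmetric} if it is isomorphic to a field of symmetric matrices in $\Mat_n\Qbb$.
\end{definition}

Symmetric fields are totally real. Conversely, by a theorem of Bender~\cite[Theorem~1]{bender}, a monic rational polynomial of odd degree whose roots are all real is the characteristic polynomial of a rational symmetric matrix. So every totally real field of odd degree is symmetric. By Hilbert's irreducibility theorem there are also infinitely many symmetric fields of each even degree. From now on $K$ denotes a symmetric field.

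\begin{theorem}\label{thmB}
Every symmetric field $K$ of degree $n\ge9$ has a $\Qbb$-basis of positive numbers whose Brun orbit is not eventually periodic.
\end{theorem}

As in Corollary~\ref{corA}, the height in $\PP^{n-1}K$ tends to infinity along this orbit.

We use Podsypanin's form of the algorithm, which performs at once all consecutive subtractions from the same coordinate. Let
\[
\Ccal=\set{x\in\Rbb^n:x_1>x_j>0\text{ for }j=2,\ldots,n}.
\]
For $a\ge1$ and $2\le j\le n$, let $M(a,j)\in\GL_n\Zbb$ act as $\smat a110$ on the coordinates $1,j$, and as the identity on the others. The \newword{digit} of $x\in\Ccal$ is the matrix $M=M(a,j)$, where $x_j$ is the second largest coordinate and $a=\floor{x_1/x_j}$, and the next vector is $M\m x\in\Ccal$. Up to the order of the coordinates, this is Brun's algorithm observed at the times when the position of the maximum changes. So an orbit that is eventually periodic in the original form remains so in this one. We need three evident facts:
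\begin{itemize}
\item every digit is a symmetric matrix;
\item for every digit $M$ and every $x\in\Ccal$, the vector $Mx$ lies in $\Ccal$ and has digit $M$;
\item if $\Pi$ is a permutation matrix fixing the first coordinate and $x$ has digit $M$, then $\Pi x$ has digit $\Pi M\Pi\m$.
\end{itemize}
The first two express the well-known self-duality of the algorithm~\cite{schweiger}.

Realize $K$ as a field of symmetric matrices in $\Mat_n\Qbb$. These matrices have a common eigenvector $v\in K^n$, on which each of them acts as the corresponding real number. Since $\Qbb^n$ has no proper nonzero $K$-invariant subspace, the coordinates of $v$ are a $\Qbb$-basis of $K$. It follows that any rational matrix with eigenvector $v$ belongs to $K$: its difference with a suitable element of $K$ annihilates $v$, and so is zero. After changing the signs and the order of the coordinates, which preserves symmetry, we have $v\in\Ccal$.

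Let $M_1,M_2,\ldots$ be the successive digits of $v$. We set $W_k=M_1\cdots M_k$ and $v_k=W_k\m v$.

\begin{lemma}\label{palindrome}
Assume that the orbit of $v$ is eventually periodic. Then some $v_p$, with $p\ge1$, is proportional to $\Pi v$ for a permutation matrix $\Pi$. For any such $p$ and $\Pi$, the matrix $E=W_p\Pi$ belongs to $K$ and
\[
E=W_hXW_h^t,
\]
where $h=\floor{p/2}$, and $X$ equals $\Pi$ if $p$ is even and $M_{h+1}\Pi$ if $p$ is odd.
\end{lemma}
\begin{proof}
Suppose that $v_{k+p}$ is proportional to $\Pi v_k$; necessarily $\Pi$ fixes the first coordinate. The matrix $E=W_{k+p}\Pi W_k\m$ has eigenvector $v$, so it belongs to $K$ and is symmetric. Transposing $EW_k=W_{k+p}\Pi$ we get $W_{k+p}^t=\Pi W_k^tE$. Hence $W_{k+p}^tv$ is proportional to $\Pi W_k^tv$.

Extend the sequence of digits to the left by setting $M_{1-i}=M_i$. The successive digits of $W_k^tv=M_k\cdots M_1v$ are then $M_k,M_{k-1},M_{k-2},\ldots$, and similarly for $k+p$. Comparing the digits of our two proportional vectors, we obtain
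\begin{equation}\label{shift}
M_{i+p}=\Pi M_i\Pi\m\qquad\text{for every }i\le k.
\end{equation}
The instances $1\le i\le k$ show that $v_p=M_{p+1}\cdots M_{p+k}v_{k+p}$ is proportional to $\Pi v$. We may therefore take $k=0$. The instances $i\le0$ read $M_{p+1-j}=\Pi M_j\Pi\m$ for $j\ge1$. Thus $M_{p-h+1}\cdots M_p\Pi=\Pi W_h^t$, which is the stated formula.
\end{proof}

We give $\Qbb^n$ the usual scalar product, and call a lattice in $\Qbb^n$ \newword{standard} if it has an orthonormal basis. The following theorem will be proved in~\S\ref{lattices}.

\begin{theorem}\label{thmL}
Let $K\subset\Mat_n\Qbb$ be a field of symmetric matrices, of degree $n\ge9$. Then there exists a standard lattice $L\subset\Qbb^n$ such that:
\begin{enumerate}
\item every $E\in K$ with $EL=L$ has the form $\pm\eta^2$, for some $\eta\in K$;
\item if $\eta\in K$ satisfies $\eta^2L=L$, and $\eta L$ is standard, then $\eta L=L$.
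\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Use an orthonormal basis of $L$ as the coordinate system. Then $L=\Zbb^n$, and $K$ still consists of rational symmetric matrices. Let $v\in\Ccal$ be as above, and suppose that its orbit is eventually periodic. Apply Lemma~\ref{palindrome} with $p$ as small as possible.

The matrix $E$ belongs to $K\cap\GL_n\Zbb$, and its eigenvalue on $v$ is positive. By~(1), $E=\eta^2$ is positive definite, and hence so is $X$. The $j$-th diagonal entry of $M(a,j)\Pi$ is zero, and a permutation matrix other than the identity also has a zero on its diagonal. Therefore $p=2h$, $\Pi=1$, and $\eta^2=W_hW_h^t$.

This says that $Q=\eta\m W_h$ is an orthogonal matrix. So the lattice $\eta L=\eta\m L=Q\Zbb^n$ is standard, and by~(2) it equals $\Zbb^n$. Thus $Q$ is a signed permutation matrix. The positive vector $v_h=Q\m\eta\m v$ is then proportional to a permutation of $v$. Since $1\le h<p$, this contradicts the minimality of $p$.
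\end{proof}

\section{Independent lattices}\label{lattices}

We obtain $L$ by moving $\Zbb^n$ at finitely many primes. Property~(1) will follow from a congruence condition on units. For~(2) we must arrange that $L$ be standard while finitely many of its translates are not.

Let $n\ge9$, and let $\mathcal S$ be a nonempty finite set of odd primes. We write $\Spin_n$ for the spin group of the sum of $n$ squares, and set
\[
G=\prod_{p\in\mathcal S}\Spin_n(\Qbb_p).
\]
We let $\Lambda$ be the stabilizer of $\Zbb[1/\mathcal S]^n$ in $\Spin_n(\Qbb)$. The following facts are standard; see~\cite[Chapters~4, 5, 7]{platonovrapinchuk}.
\begin{itemize}
\item $\Lambda$ is a cocompact lattice in $G$, and its finite-index subgroups are Zariski dense.
\item Each $\Spin_n(\Qbb_p)$ is perfect and is generated by one-parameter unipotent subgroups. Its quotient $\overline G_p$ by its finite center is a simple group.
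\end{itemize}

For $g=(g_p)$ in $G$, or in $\prod_{p\in\mathcal S}\GL_n\Qbb_p$, and for a lattice $L\subset\Qbb^n$, we denote by $gL$ the lattice whose completion is $g_pL_p$ for $p\in\mathcal S$, and $L_p$ otherwise. The isometry class of $g\Zbb^n$ is a locally constant function of $g\in\Lambda\backslash G$. The positive definite odd unimodular lattices of rank $n$ form a single spinor genus. By strong approximation, all of them therefore occur among the values of this function~\cite[\S\S102, 104, 106]{omeara}. In particular, both $\Zbb^n$ and the nonstandard lattice $E_8\oplus\Zbb^{n-8}$ occur.

A \newword{similitude} is an element $\omega=(\omega_p)\in\prod_{p\in\mathcal S}\GL_n\Qbb_p$ such that every $\omega_p^t\omega_p$ is scalar. Conjugation by $\omega_p$ is an automorphism of $\SO_n$ and lifts to $\Spin_n$. We write $g\mapsto\omega g\omega\m$ for the resulting automorphism of $G$. We say that $\omega$ is \newword{rational} if there is a single $\rho\in\GL_n\Qbb$ such that $\omega_p\in\Qbb_p^*\rho$ for every $p\in\mathcal S$.

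\begin{lemma}\label{ratner}
Let $\omega_1,\ldots,\omega_m$ be similitudes such that $\omega_j\omega_i\m$ is not rational for $i\ne j$. Let
\[
\Delta=\set{(\omega_1g\omega_1\m,\ldots,\omega_mg\omega_m\m):g\in G}.
\]
Then $\Lambda^m\Delta$ is dense in $G^m$.
\end{lemma}
\begin{proof}
The group $\Delta$ is generated by one-parameter unipotent subgroups. By Ratner's orbit closure theorem~\cite[Theorem~2]{ratner} (see also~\cite{margulistomanov}), the closure of $\Lambda^m\Delta$ is $\Lambda^mH$, for a closed subgroup $H\supseteq\Delta$ in which $\Lambda'=H\cap\Lambda^m$ is a lattice. This lattice is cocompact, because $\Lambda^m\backslash G^m$ is compact.

Modulo its center, $G^m$ is a product of simple groups, with $m$ copies of each $\overline G_p$. Assume first that $H$ maps onto the product of every pair of these factors. Fix one factor, and take iterated commutators of elements of $H$, each of which is trivial in one of the other factors. These show that the image of $H$ contains the fixed factor. So $H$ maps onto the whole product and, $G^m$ being perfect, $H=G^m$.

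It remains to see that no pair can be missed. Pairs of factors belonging to different primes are already filled by $\Delta$. So suppose that $H$ does not map onto the product of the $i$-th and $j$-th copies of $\overline G_p$, and let $\omega=\omega_j\omega_i\m$. The image of $\Delta$ in this product is the graph of conjugation by $\omega_p$. The graph of an automorphism of a nonabelian simple group is a maximal subgroup of its square, so this is also the image of $H$. In terms of matrices,
\[
\gamma_j=\pm\omega_p\gamma_i\omega_p\m\qquad\text{for every }(\gamma_1,\ldots,\gamma_m)\in\Lambda'.
\]
The $i$-th projection maps $H$ onto $G$, so the $\gamma_i$'s form a finite-index subgroup of $\Lambda$. By Zariski density they span $\Mat_n\Qbb$. Hence conjugation by $\omega_p$ preserves $\Mat_n\Qbb$ and, by the Skolem--Noether theorem, agrees with conjugation by some $\rho\in\GL_n\Qbb$. Thus $\gamma_j=\pm\rho\gamma_i\rho\m$ as rational matrices.

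Now let $\ell$ be any prime in $\mathcal S$, and consider only the components at $\ell$. The matrix $h_j\m\rho h_i$ is, up to sign, a continuous function of $h\in\Lambda'\backslash H$, and so it is bounded. Restricting to $\Delta$, we find that $g\m(\omega_j\m\rho\omega_i)g$ is bounded as $g$ varies in $\Spin_n(\Qbb_\ell)$. Along a one-parameter unipotent subgroup this is a bounded polynomial, hence a constant. So $\omega_j\m\rho\omega_i$ commutes with $\Spin_n(\Qbb_\ell)$, and is scalar at $\ell$. This means that $\omega$ is rational, contrary to our hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmL}]
Let $\mathcal O=K\cap\Mat_n\Zbb$, which is an order in $K$. Let $U$ be the image of $\mathcal O^*$ in $K^*/\Qbb^*$. It is isomorphic to $\mathcal O^*/\set{\pm1}$, and is free abelian of rank $n-1$. Let $V$ be the $2$-torsion subgroup of $K^*/\Qbb^*$. It is finite, since its nontrivial elements are the classes of the numbers $\sqrt e\in K$, with $e$ squarefree. The group $UV=U\times V$ is finitely generated, and its subgroup of squares is $U^2$. We call a prime \newword{good} if it divides neither $2$, nor the discriminant of $\mathcal O$, nor any of these integers $e$.

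If $p$ is good, then $\mathcal O_p=\mathcal O\otimes\Zbb_p$ is the maximal order of $K\otimes\Qbb_p$. Its unit group is the direct product of a finite $2$-group, a finite group of odd order, and a pro-$p$ group. For $u\in\mathcal O_p^*$, let $\omega_p(u)$ be the component of $u$ in the $2$-group. It is a symmetric matrix that preserves $\Zbb_p^n$. Given a finite set $\mathcal S$ of good primes, we set $\omega(u)=(\omega_p(u))_{p\in\mathcal S}$. There is a sequence of odd exponents $N$ such that
\begin{equation}\label{oddpowers}
u^N\longrightarrow\omega(u)\qquad\text{in }\prod_{p\in\mathcal S}\mathcal O_p^*.
\end{equation}
Taking each $\omega_p(u)$ modulo scalars gives a homomorphism $\psi$ from $UV$ to a finite $2$-group.

\medskip
\noindent\emph{Claim.} The set $\mathcal S$ can be chosen so that $\ker\psi\subseteq U^2$.

\smallskip
\noindent\emph{Proof of Claim.} Let $B$ be the unit group of the Galois closure of $K$. The map $u\mapsto(\sigma u/\tau u)_{\sigma,\tau}$, where $\sigma,\tau$ run over the embeddings of $K$, is an injective homomorphism from $UV$ to a power of $B$. By the Artin--Rees lemma there is a power $r$ of $2$ such that every element whose image is an $r$-th power lies in $U^2$. By Chevalley's theorem~\cite[Th\'eor\`eme~1]{chevalley}, there is an integer $f>1$, prime to any given integer, such that every element of $B$ congruent to $1$ modulo $f$ lies in $B^r$. We take $f$ to be a product of good primes, and let $\mathcal S$ be the set of its prime divisors.

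Suppose that $\psi(u)=1$. By~\eqref{oddpowers}, some odd power $u^N$ is congruent modulo $f$ to a rational integer prime to $f$. All ratios of conjugates of $u^N$ are then congruent to $1$. Hence $u^N\in U^2$, and so $u\in U^2$. This proves the claim.

\medskip
Let $A$ be the set of elements of order at most $2$ in $\psi(U)$. For each $a\in A$ choose $u_a\in\mathcal O^*$ with $\psi(u_a)=a$, taking $u_1=1$, and set $\omega_a=\omega(u_a)$. The components of $\omega_a$ are symmetric and have scalar squares, so $\omega_a$ is a similitude. Moreover $\omega_a\Zbb^n=\Zbb^n$.

We check the hypothesis of Lemma~\ref{ratner}. Suppose that $\omega_a\omega_b\m$ is rational, with matrix $\rho$. Then $\rho$ commutes with $K$, so it belongs to $K$; also, $\rho^2$ is scalar. Thus $\rho$ defines an element of $V$, and $\psi(\rho)=ab\m$. By the Claim, $\rho u_a\m u_b$ lies in $U$. Since $U\cap V$ is trivial, $\rho$ is scalar and $a=b$.

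By Lemma~\ref{ratner} we can prescribe independently the isometry classes of the lattices
\[
\omega_ag\omega_a\m\Zbb^n=\omega_ag\Zbb^n,\qquad a\in A.
\]
We choose $g\in G$ such that $L=g\Zbb^n$ is standard, while
\begin{equation}\label{eight}
\omega_aL\simeq E_8\oplus\Zbb^{n-8}\qquad\text{for every }a\ne1.
\end{equation}
By~\eqref{oddpowers}, if $u\in\mathcal O^*$ has $\psi(u)=a\in A$, then
\begin{equation}\label{translate}
u^NL=\omega_aL\qquad\text{for some odd }N.
\end{equation}

We prove~(1). Let $EL=L$. Then $E$ is a unit of the maximal order of $K$, and it preserves $\Zbb_p^n$ for $p\notin\mathcal S$. As $\mathcal O$ is maximal at the primes in $\mathcal S$, we have $E\in\mathcal O^*$. If $\psi(E)\ne1$, then some power $u$ of $E$ has $\psi(u)=a$ of order exactly $2$. By~\eqref{translate} we get $\omega_aL=L$, which contradicts~\eqref{eight}. So $\psi(E)=1$ and, by the Claim, $E=\pm\eta^2$ with $\eta\in\mathcal O^*$.

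We prove~(2). Let $\eta^2L=L$. The previous paragraph, applied to the totally positive element $E=\eta^2$, shows that $\eta\in\mathcal O^*$ and that $a=\psi(\eta)$ belongs to $A$. All odd powers of $\eta$ map $L$ to $\eta L$, so $\eta L=\omega_aL$ by~\eqref{translate}. If this lattice is standard, then $a=1$ by~\eqref{eight}, and $\eta L=L$. This establishes Theorem~\ref{thmL}, and with it Theorem~\ref{thmB}.
\end{proof}

\begin{remark}
The bound $n\ge9$ is needed for~\eqref{eight}. For $n\le8$ every positive definite odd unimodular lattice of rank $n$ is standard, and the obstruction disappears.
\end{remark}

\end{document}
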